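# Optimal constants in Gelfond's criterion and in approximation by algebraic integers of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract –** We study approximation to a transcendental real number when the degree and the logarithmic height grow at proportional rates. In this regime, uniform polynomial approximation can beat the box principle by a factor 2 in the exponent, and by no more. Approximation by algebraic integers always reaches one half of the expected exponent, and for some numbers it reaches no more. Thus the factor 2 in the two theorems of Davenport and Schmidt is optimal once the degree is allowed to grow. We also determine the best constant in Gelfond's transcendence criterion for all growth ratios of the degree and of the logarithmic height.

*2020 Mathematics Subject Classification:* 11J13, 11J82, 11J85.

## 1. Introduction and results.

Fix a real number $\kappa>0$. The height $H(P)$ of a polynomial is the largest absolute value of its coefficients. The *size* of a non-zero $P\in\mathbf Z[X]$ is
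$$t(P)=\max\{\deg P,\ \kappa^{-1}\log H(P)\},$$
and the size $t(\alpha)$ of an algebraic number is that of its minimal polynomial. Let $\mathcal P_N$ be the set of non-zero integer polynomials of size at most $N$.

We attach two exponents to a transcendental real number $\xi$. The uniform exponent $\hat\omega_\kappa(\xi)$ is the supremum of the numbers $c$ such that, *for every large integer* $N$, some $P\in\mathcal P_N$ satisfies
$$|P(\xi)|\le \exp(-c\kappa N^2).$$
The exponent $\tau_\kappa(\xi)$ is the supremum of the numbers $c$ such that *infinitely many algebraic integers* $\alpha$ satisfy
$$|\xi-\alpha|\le\exp(-c\kappa\, t(\alpha)^2).$$
The set $\mathcal P_N$ has $\exp((1+o(1))\kappa N^2)$ elements, so the expected value of both exponents is $1$. Indeed, the box principle gives $\hat\omega_\kappa(\xi)\ge1$ for every $\xi$, and the Borel–Cantelli lemma gives $\tau_\kappa(\xi)\le 1$ for almost every $\xi$. Our aim is to find the largest value of $\hat\omega_\kappa$ and the smallest value of $\tau_\kappa$.

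That $\hat\omega_\kappa$ is bounded is the content of Gelfond's criterion [7]. The version recorded in Theorem 11 of [19] gives $\hat\omega_1\le6$. Refinements and extensions are due to Brownawell [3], Philippon [11] and Laurent and Roy [9], among others. For approximation by algebraic numbers of large degree, the right order of magnitude is known, with small numerical constants; see [6], [10] and Chapter 8 of [4].

For a fixed degree $n\ge 3$, Davenport and Schmidt [5] bounded the uniform polynomial exponent by $2n-1$. They also obtained approximation by algebraic integers of degree at most $n$ with exponent $\lfloor (n+1)/2\rfloor$. Each bound differs from the expected value $n$ by a factor close to $2$. Poëls [12] and Poëls and Roy [13] improved the lower order terms, by amounts of order $n^{1/3}$ and $n^{1/2}$ respectively. The optimal exponents for quadratic polynomials and for cubic integers are known from [1], [5] and [16].

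We show that, when the degree grows with the height, the same factor $2$ occurs and cannot be reduced.

**Theorem 1.** *Let $\kappa>0$. Every transcendental real number $\xi$ satisfies*
$$\hat\omega_\kappa(\xi)\le2\qquad\text{and}\qquad\tau_\kappa(\xi)\ge\frac12 .$$
*Conversely, there is a transcendental real number $\xi$ such that*
$$\hat\omega_\kappa(\xi)=2\qquad\text{and}\qquad\tau_\kappa(\xi)=\frac12 .$$

The lower bound for $\tau_\kappa$ is obtained with real algebraic integers. For the number that we construct, the exponent remains $1/2$ if one admits all algebraic numbers whose minimal polynomial has an odd leading coefficient.

Gelfond's criterion is usually stated for general sequences of degrees and heights. The best constant can be found in that form too.

**Theorem 2.** *Let $a,b\ge1$. Let $(\delta_n)$ be a non-decreasing sequence of positive integers and $(\sigma_n)$ a non-decreasing sequence of positive real numbers, such that*
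$$\limsup\frac{\delta_{n+1}}{\delta_n}\le a,\qquad\limsup\frac{\sigma_{n+1}}{\sigma_n}\le b,\qquad \frac{\sigma_n}{\log 2\delta_n}\to+\infty. \tag{1}$$
*Let $\xi\in\mathbf C$ and $c>a+b$. Suppose that for every large $n$ there is a non-zero $P_n\in\mathbf Z[X]$ with*
$$\deg P_n\le\delta_n,\qquad \log H(P_n)\le\sigma_n,\qquad |P_n(\xi)|\le\exp(-c\,\delta_n\sigma_n). \tag{2}$$
*Then $\xi$ is algebraic, and $P_n(\xi)=0$ for every large $n$.*

*Conversely, for all $a,b\ge1$ there are sequences satisfying (1) and a transcendental real number $\xi$ such that, for each $c<a+b$, the system (2) has a non-zero solution for every large $n$.*

For comparison, the constant in Brownawell's criterion is $2a+1$ when $a=b$.

The direct half of Theorem 2 is proved in Section 2. The argument is classical in outline, and uses a descent on the index as in [11]; we only take care to lose nothing in the constants. Section 3 gives the bound $\tau_\kappa\ge1/2$. It rests on the Hankel matrices of Davenport and Schmidt (see also [8], [17]), with estimates that are uniform in the degree.

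The converse statements occupy Sections 4–7. We build a Cauchy sequence of algebraic integers, each nearly as close to its predecessor as Liouville's inequality permits. Powers of their minimal polynomials are then small at every scale. Two consecutive minimal polynomials also have a common root modulo $2$, and a computation of residues turns this into a lower bound for all polynomials with an odd constant term.

Our construction needs unbounded degrees, and it does not settle the corresponding problems in fixed degree. Two further questions are left open: to describe all the values taken by $(\hat\omega_\kappa,\tau_\kappa)$, and to find the least value of the analogue of $\tau_\kappa$ for arbitrary algebraic numbers.

## 2. The criterion.

For a non-zero polynomial $P$, let $L(P)$ and $\|P\|$ be the $\ell^1$ and $\ell^2$ norms of its coefficients. Let $M(P)$ be its Mahler measure, and put $m(P)=\log M(P)$. For $P\in\mathbf Z[X]$ we have
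$$1\le M(P)\le\|P\|\le L(P)\le2^{\deg P}M(P).$$
An *irreducible* polynomial will mean a non-constant irreducible element of $\mathbf Z[X]$ with positive leading coefficient.

Fix $\xi\in\mathbf C$. For an integer $\delta\ge1$, put
$$\nu(P)=\sum_\alpha\log^+\frac1{|\xi-\alpha|},\qquad \nu_\delta(P)=\sum_\alpha\log^+\frac1{2\delta|\xi-\alpha|},$$
where $\alpha$ runs through the roots of $P$ with multiplicities. The value $+\infty$ is allowed. Like $m$ and $\deg$, these functions are additive on products. For non-zero $P\in\mathbf Z[X]$,
$$-\log|P(\xi)|\le\nu(P)\le\nu_\delta(P)+(\deg P)\log2\delta. \tag{3}$$

We need a form of Liouville's inequality which remains valid when $Q$ divides $P$.

**Lemma 1.** *Let $P\in\mathbf Z[X]$ be non-zero, with $\deg P\le\delta$ and $\log H(P)\le\sigma$. Let $Q$ be irreducible of degree $d$, and let $j\ge0$ be its multiplicity in $P$. For any divisor $R$ of $P$ prime to $Q$, we have*
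$$\min\{\nu_\delta(Q),\nu_\delta(R)\}\le\delta\, m(Q)+d\sigma+d\log\Big(2\delta\binom\delta j\Big).$$

*Proof.* Let $F=\sum f_kX^k\in\mathbf C[X]$ have degree at most $\delta$ and vanish at $\beta$. The coefficient of $X^i$ in $F/(X-\beta)$ is $\sum_{k>i}f_k\beta^{k-i-1}$. When $\beta\neq0$, it also equals $-\sum_{k\le i}f_k\beta^{k-i-1}$. Using the first expression if $|\beta|\le1$ and the second otherwise, we get
$$L\big(F/(X-\beta)\big)\le\delta L(F).$$

Put $S=P^{(j)}/j!\in\mathbf Z[X]$, and let $\alpha$ be a root of $Q$. Then $S(\alpha)\ne0$. Let $F$ be the quotient of $P$ by $\prod(X-\beta)$, the product being taken over the roots $\beta$ of $R$ with $\delta|\alpha-\beta|<1$. Since $F$ vanishes to order $j$ at $\alpha$, we have $S(\alpha)=(F^{(j)}(\alpha)/j!)\prod(\alpha-\beta)$. Hence
$$|S(\alpha)|\le\binom\delta jL(P)\max(1,|\alpha|)^\delta\prod_{R(\beta)=0}\min(1,\delta|\alpha-\beta|).$$
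If $q$ is the leading coefficient of $Q$, then $q^\delta\prod_\alpha S(\alpha)$ is a non-zero integer. As $L(P)\le2\delta e^\sigma$, the right-hand side of the lemma is therefore at least
$$\sum_{\alpha,\beta}\log^+\frac1{\delta|\alpha-\beta|}.$$
Each term is at least $\min(x_\alpha,x_\beta)$, where $x_z=\log^+(1/(2\delta|\xi-z|))$. Finally, $\sum_{\alpha,\beta}\min(x_\alpha,x_\beta)\ge\min(\sum x_\alpha,\sum x_\beta)$, because the minimum is subadditive in each non-negative variable. ∎

We now prove the direct half of Theorem 2. Put
$$w_n(P)=\delta_n\,m(P)+\sigma_n\deg P,\qquad \varepsilon_n=\sigma_n^{-1}\log2\delta_n,$$
and choose $\eta>0$ with $c>(1+\eta)(a+b)$. By (1), (2) and (3), we have $\varepsilon_n\to0$ and
$$\max\{w_n(P_n),w_n(P_{n+1})\}\le(a+b+o(1))\delta_n\sigma_n,\qquad\nu(P_n)\ge c\,\delta_n\sigma_n. \tag{4}$$
By additivity, for large $n$ the polynomial $P_n$ has an irreducible factor $Q_n$ with $\nu(Q_n)\ge(1+\eta)w_n(Q_n)$.

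Let $Q$ be an irreducible factor of $P_{n+1}$ with $\nu(Q)\ge(1+\eta)w_n(Q)$. If $Q$ does not divide $P_n$, then Lemma 1 with $P=R=P_n$ and $j=0$ gives
$$\min\{(1+\eta-\varepsilon_n)w_n(Q),\ (c-\varepsilon_n)\delta_n\sigma_n\}\le(1+\varepsilon_n)w_n(Q).$$
Since $0<w_n(Q)\le w_n(P_{n+1})$, this contradicts (4) for $n\ge n_0$, where $n_0$ does not depend on $Q$. So $Q$ divides $P_n$.

The functions $w_n$ are non-decreasing in $n$. Descending on the index, we find that $Q_n$ divides $P_k$ for $n_0\le k\le n$. In particular $Q_n$ divides $P_{n_0}$, so one polynomial $Q$ equals $Q_n$ for infinitely many $n$. It divides every $P_k$ with $k\ge n_0$. It also satisfies $\nu(Q)\ge\sigma_n$ for infinitely many $n$, whence $Q(\xi)=0$. This is the required conclusion.

Taking $\delta_n=n$ and $\sigma_n=\kappa n$, we obtain the bound $\hat\omega_\kappa(\xi)\le2$ of Theorem 1.

## 3. Approximation by algebraic integers.

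In this section $\xi$ is a transcendental real number, and we prove that $\tau_\kappa(\xi)\ge1/2$. Fix $0<\gamma<1/2$ and put
$$\eta=\frac{1-2\gamma}4,\qquad h(P)=\kappa\deg P+m(P).$$
Implied constants may depend on $\xi$, $\kappa$ and $\gamma$. Call an integer $N$ *regular* if every irreducible $Q$ which divides an element of $\mathcal P_N$ satisfies
$$\nu(Q)<(1+\eta)N\,h(Q).$$

**Lemma 2.** *There are infinitely many regular integers.*

*Proof.* Otherwise, for each large $N$, some element of $\mathcal P_N$ has an irreducible factor $Q_N$ with $\nu(Q_N)\ge(1+\eta)Nh(Q_N)$. The function $\nu$ takes finite values, and only finitely many integer polynomials have bounded $h$. Therefore $h(Q_N)\to\infty$, and $Q_N\ne Q_{N+1}$ for infinitely many $N$.

For such an $N$, put $\delta=N+1$, and name these two polynomials $Q$ and $R$ so that $\nu_\delta(Q)\le\nu_\delta(R)$. Choose $P\in\mathcal P_\delta$ divisible by $R$. The multiplicity $j$ of $Q$ in $P$ satisfies $j\,h(Q)\le h(P)=O(N)$. Hence $j=o(N)$ and $\log\binom\delta j=o(N)$. Lemma 1 and (3) now give
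$$\nu(Q)\le\delta\,h(Q)+o(N\deg Q)=(1+o(1))N\,h(Q),$$
a contradiction. ∎

The numerical part of the next proof is an arithmetic counterpart of Reider's argument for linear systems on surfaces [14].

**Lemma 3.** *Let $N$ be a large regular integer. There is no non-zero linear form $y$ on $\mathbf R[X]_{\le2N}$ which is integral on integer polynomials and satisfies*
$$|y(P)|\le e^{-2\kappa N}\|P\|+e^{4\gamma\kappa N^2}|P(\xi)|\qquad\text{for all }P.$$

*Proof.* Suppose that $y$ exists. By the Hahn–Banach theorem, we can write $y(P)=AP(\xi)+y_0(P)$ with $|A|\le e^{4\gamma\kappa N^2}$ and $|y_0(P)|\le e^{-2\kappa N}\|P\|$. The integer Hankel matrix $Y=(y(X^{i+j}))_{0\le i,j\le N}$ then splits as
$$Y=A\,v\,{}^tv+Y_0,\qquad v={}^t(1,\xi,\dots,\xi^N),$$
where $Y_0$ has operator norm at most $\varepsilon=(N+1)e^{-2\kappa N}$. So the largest singular value $s$ of $Y$ is at most $\exp(4\gamma\kappa N^2+O(N))$, and the others are at most $\varepsilon$.

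Let $d\ge1$ be the rank of $Y$ and let $W\subset\mathbf R[X]_{\le N}$ be its kernel. Let $\Delta\ge1$ be the covolume of $W\cap\mathbf Z[X]$, with $\Delta=1$ if $W=0$. By duality of heights [18], a primitive integer Plücker vector $u$ of $W^\perp$ has norm $\Delta$. The matrix $\bigwedge^dY$ is a non-zero integer multiple of $u\,{}^tu$. Hence
$$\Delta^2\le s\,\varepsilon^{d-1}. \tag{5}$$
Taking logarithms, we find for large $N$ that
$$\kappa Nd+\log\Delta\le2\gamma\kappa N^2+O(N\log N)\le(1-3\eta)\kappa N^2. \tag{6}$$
In particular $d\le(1-3\eta)N$.

We recall the structure of $W$. Identify $\mathbf R[X]_{\le k}$ with the space $F_k$ of binary forms of degree $k$. Let $D$ be the greatest common divisor of the forms in $W$, and let $d_0$ be its degree. Comparing dimensions gives $d_0\le d<N$. The space $D^{-1}W$ contains two coprime forms of degree $N-d_0$, so the products $W\cdot F_N$ span $DF_{2N-d_0}$. As $y$ vanishes on these products, we have $DF_{N-d_0}\subset W$. Thus $d_0=d$. Returning to polynomials, we get
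$$W=D\cdot\mathbf R[X]_{\le N-d},$$
where $D\in\mathbf Z[X]$ is primitive and has degree at most $d$.

Put $n=N-d+1\le N$ and $\mu=m(D)$. By (6), we have $\log\Delta\le(1-3\eta)\kappa Nn$. Minkowski's theorem gives a non-zero element of $W\cap\mathbf Z[X]$ of norm at most $\sqrt n\,\Delta^{1/n}$. Hence *$D$ divides an element of $\mathcal P_N$*.

The polynomials $D,XD,\dots,X^{N-d}D$ form a basis of $W\cap\mathbf Z[X]$. Since $\|DT\|\ge M(D)$ for every monic real polynomial $T$, Gram–Schmidt orthogonalization gives $\log\Delta\ge n\mu$. Then (6) implies $(N-d)(\kappa N-\mu)\ge3\eta\kappa N^2$, so that $\mu\le(1-3\eta)\kappa N$. Together with the bound on $d$, this yields
$$2d\mu\le(1-3\eta)N(\kappa d+\mu). \tag{7}$$

It remains to estimate $D(\xi)$. By (5), we have $s\ge1\ge2\varepsilon$, and so $|A|\,\|v\|^2\ge s/2$. For $P\in W$, the equation $YP=0$ gives $|A|\,|P(\xi)|\,\|v\|\le\varepsilon\|P\|$. Using (5) again, we obtain
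$$|P(\xi)|\le2\varepsilon^d\Delta^{-2}\|P\|\,\|v\|.$$
Take $P=D$ if $|\xi|\le1$, and $P=X^{N-d}D$ otherwise. Since $\|D\|\le2^de^\mu$, it follows from (3) and (7) that
$$\begin{aligned}\nu(D)&\ge2\kappa Nd+2(N-d)\mu-O(d\log N)\\&\ge(1+3\eta)N(\kappa d+\mu)-O(d\log N)\ >\ (1+\eta)N\,h(D)\end{aligned}$$
for large $N$. By additivity, some irreducible factor of $D$ contradicts the regularity of $N$. ∎

We finish as in [5]. Let $N$ be a large regular integer, and give $\mathbf R[X]_{\le2N}$ the Euclidean norm
$$\|P\|_*=\big(e^{-4\kappa N}\|P\|^2+e^{8\gamma\kappa N^2}P(\xi)^2\big)^{1/2}.$$
By Lemma 3, the lattice dual to $\mathbf Z[X]_{\le2N}$ has first minimum greater than $1$. Banaszczyk [2] proved that, in dimension $n$, the covering radius of a lattice times the first minimum of its dual is at most $n/2$. Hence $4\mathbf Z[X]_{\le2N}$ has covering radius at most $6N$.

Put $\rho=\max(1,|\xi|)$, $B=25N^3\rho^2e^{2\kappa N}$ and
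$$T=(X-\xi)\big(X^{2N}+B(X^{2N-2}+1)\big).$$
There is a monic $P\in\mathbf Z[X]$ of degree $2N+1$, congruent to $X^{2N+1}+2$ modulo $4$, with $\|P-T\|_*\le6N$. It is irreducible by Eisenstein's criterion. It satisfies
$$t(P)\le2N+O(\log N),\qquad|P(\xi)|\le6Ne^{-4\gamma\kappa N^2},$$
and
$$P'(\xi)\ge B\rho^{2N-2}-24N^3e^{2\kappa N}\rho^{2N}\ge1.$$
Since $|P''|\le e^{O(N)}$ on $[\xi-1,\xi+1]$, the polynomial $P$ has a real root $\alpha$ with $|\xi-\alpha|\le2|P(\xi)|$. By Lemma 2 this happens for infinitely many $N$. Therefore $\tau_\kappa(\xi)\ge\gamma$ for every $\gamma<1/2$, and the direct half of Theorem 1 is proved.

## 4. The inverse problem.

It is convenient to construct $1/\xi$ rather than $\xi$. In Sections 5 and 6 we prove the following statement.

**Proposition.** *There is a transcendental number $\zeta\in[2/5,3/5]$ with the following properties as $N\to\infty$.*

(i) *Some $P\in\mathcal P_N$ satisfies $|P(\zeta)|\le\exp(-(2-o(1))\kappa N^2)$.*

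(ii) *Every $P\in\mathcal P_N$ with $P(0)$ odd satisfies $|P(\zeta)|\ge\exp(-(\frac12+o(1))\kappa N^2)$, uniformly in $P$.*

Let us deduce the converse half of Theorem 1, with $\xi=1/\zeta$. The reciprocal polynomial $P^*=X^{\deg P}P(1/X)$ has size at most $t(P)$, and $P^*(\xi)=\xi^{\deg P}P(\zeta)$. So (i) gives $\hat\omega_\kappa(\xi)\ge2$.

Next, let $\alpha$ be an algebraic number with $|\xi-\alpha|\le1$, whose minimal polynomial $F$ has an odd leading coefficient. Put $N=\lceil t(\alpha)\rceil$. Then (ii) applies to $F^*$, and
$$|F^*(\zeta)|\le|F(\xi)|\le e^{O(N)}|\xi-\alpha|.$$
Hence $\tau_\kappa(\xi)\le1/2$. By Sections 2 and 3, both inequalities are equalities.

## 5. Constructing admissible polynomials.

Call $Q\in\mathbf Z[X]$ *admissible* if it is monic and irreducible, if $Q(0)=2$, and if it has exactly two roots in the closed unit disc, namely real numbers
$$\theta\in(2/5,3/5)\qquad\text{and}\qquad\vartheta\in(-1/10,1/10).$$
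We call $\theta$ the *principal root*, and the roots outside the disc the *outer roots*. For example, $X^3+200X^2-100X+2$ is admissible.

The next lemma produces an admissible polynomial whose principal root is very close to a given one.

**Lemma 4.** *Let $Q$ be admissible of degree $d$. Let $1<r<\lambda$, and assume that the outer roots of $Q$ have modulus greater than $r$. For infinitely many integers $J>0$, there is an admissible polynomial of degree $J+2$ of the form*
$$\tilde Q=Q+XG,$$
*where $G\in\mathbf Z[X]$ and $G(\theta)$ is a unit of $\mathbf Z[\theta]$, with the following properties. As $J\to\infty$, uniformly on compact subsets of $\mathbf C$,*
$$\lambda^{-J}G(z)=\frac{z-\theta}{\vartheta-\theta}+\Big(\frac zr\Big)^J+o\Big(1+\Big|\frac zr\Big|^J\Big). \tag{8}$$
*On the unit circle,*
$$\tfrac12\lambda^J\le|\tilde Q(z)|\le6\lambda^J. \tag{9}$$
*The principal root $\tilde\theta$ of $\tilde Q$ satisfies $|\tilde Q'(\tilde\theta)|\asymp\lambda^J$ and*
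$$|Q(\tilde\theta)|\asymp|\tilde\theta-\theta|\asymp\big(\lambda^dr^{2-d}M(Q)\big)^{-J}. \tag{10}$$
*The implied constants do not depend on $J$.*

*Proof.* An element of the algebra $\mathbf R[X]/(Q)$ is determined by its values at the roots of $Q$. Define such an element $\psi$ by
$$\psi(\vartheta)=\lambda,\qquad\psi(\alpha)=\lambda\alpha/r\ \ \text{for outer }\alpha,\qquad\psi(\theta)=\big(\lambda^{d-1}r^{2-d}M(Q)\big)^{-1}<1.$$
Its norm is $\pm1$. By Dirichlet's unit theorem, the group of elements of norm $\pm1$ is compact modulo the units of $\mathbf Z[\theta]$. In a compact group, the powers of an element return arbitrarily close to the identity. So there is an infinite set of integers $J$, and for each of them a polynomial $u\in\mathbf Z[X]$ of degree less than $d$, such that $u(\theta)$ is a unit of $\mathbf Z[\theta]$ and
$$u(\alpha)=(1+o(1))\,\psi(\alpha)^J\qquad\text{at every root }\alpha\text{ of }Q.$$

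Put
$$g=X^{J+1}+\lambda^J\Big(\frac{X-\theta}{\vartheta-\theta}+\Big(\frac Xr\Big)^J\Big).$$
The difference $u-g$ is $o(|\lambda\alpha/r|^J)$ at each outer root $\alpha$, and it is $o(\lambda^J)$ at $\theta$ and at $\vartheta$. By Lagrange interpolation, there are real polynomials $A$ and $B$ of degree less than $d$, with coefficients tending to $0$, such that
$$g_1=g+\lambda^J\big((X/r)^{J-d}A+B\big)$$
agrees with $u$ at all roots of $Q$. Here $A$ is taken to vanish at $\theta$ and $\vartheta$, and $B$ at the outer roots. Thus $g_1=u+QT_1$, where $T_1$ is a monic real polynomial of degree $J+1-d$.

We now round $T_1$. Modulo $3$, the polynomial $Q+Xu$ is prime to $XQ$, because $Q(0)=2$ and $u$ is invertible modulo $Q$. By Dirichlet's theorem for $\mathbf F_3[X]$ ([15], Theorem 4.8), each invertible class modulo $XQ$ contains monic irreducible polynomials of every large degree. We can therefore choose a monic $T\in\mathbf Z[X]$ of degree $J+1-d$, with $H(T-T_1)\le2$, such that $Q+Xu+XQT$ is irreducible modulo $3$. Put $G=u+QT$. Then $G(\theta)=u(\theta)$, and $\tilde Q=Q+XG$ is monic and irreducible, with degree $J+2$ and constant term $2$.

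On a compact set, both $z^{J+1}$ and $G(z)-g_1(z)$ are $O(J\max(1,|z|)^J)$. As $\lambda>r>1$, this proves (8). In particular
$$\lambda^{-J}\tilde Q(z)\longrightarrow\frac{z(z-\theta)}{\vartheta-\theta}$$
locally uniformly in $|z|<r$. On the unit circle, the modulus of the limit lies between $4/7$ and $16/3$, which gives (9) for large $J$.

By Hurwitz's theorem, for large $J$ the polynomial $\tilde Q$ has exactly two roots in the closed unit disc, tending to $0$ and to $\theta$. They are real, by symmetry under complex conjugation. So $\tilde Q$ is admissible. Finally, $|\tilde Q'|\asymp\lambda^J$ near $\theta$, while $|\tilde Q(\theta)|=|\theta u(\theta)|\asymp\psi(\theta)^J$. The mean value theorem and the fact that $Q'(\theta)\ne0$ give (10). ∎

We now use the prime $2$ to obtain lower bounds at $\tilde\theta$. The mechanism is that of the Cayley–Bacharach theorem, in its form as a relation between residues.

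**Lemma 5.** *Keep the notation of Lemma 4. Let $0<\varepsilon<1$, and assume that*
$$d>1/\varepsilon,\qquad r^2\le\lambda^\varepsilon,\qquad|Q(z)/z|\ge\lambda^{(1-\varepsilon)d}\quad\text{for }1\le|z|\le r^2. \tag{11}$$
*If $J$ is large enough, the following holds for every integer $\ell\ge J$. Let $j$ be the least integer such that*
$$(1-\varepsilon)dj\ge(1+2\varepsilon)\ell-J. \tag{12}$$
*Then every $P\in\mathbf Z[X]$ with $\deg P\le\ell$, $H(P)\le\lambda^\ell$ and $P(0)$ odd satisfies*
$$|P(\tilde\theta)|\ge|Q(\tilde\theta)|^j.$$

*Proof.* Consider the rational function
$$\Phi(z)=\frac{P(z)}{z\tilde Q(z)}\Big(\frac z{Q(z)}\Big)^j,$$
and let $\Sigma$ be the sum of its residues at the roots of $\tilde Q$. We first show that
$$\Sigma\in\tfrac12+\mathbf Z. \tag{13}$$
Since $G(\theta)$ is a unit, there are $U,V\in\mathbf Z[X]$ with $GU=1+QV$. Evaluating at $0$ shows that $U(0)$ is odd. At a root $\beta$ of $\tilde Q$ we have $Q(\beta)=-\beta G(\beta)$. Hence $G(\beta)(U(\beta)+\beta V(\beta))=1$, and
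$$\beta/Q(\beta)=-U(\beta)-\beta V(\beta).$$
The polynomial $R=P\cdot(-U-XV)^j$ has integer coefficients and an odd constant term. The roots of $\tilde Q$ are simple, so $\Sigma$ is also the sum of the residues of $R(z)/(z\tilde Q(z))$ at these roots. The sum of all the finite residues of this last function is the coefficient of $1/z$ in its expansion at infinity. That coefficient is an integer, because $\tilde Q$ is monic. The residue at $0$ is $R(0)/2$. This proves (13).

We next show that the roots other than $\tilde\theta$ contribute little to $\Sigma$. Fix $K>\max(10,r^2)$, independent of $J$, such that all roots of $Q$ lie in $1/K<|z|<K$, and such that
$$|Q(z)/z|\ge\lambda^{d}\ \text{ on }|z|=1/K,\qquad|Q(z)/z|\ge(\lambda K)^{(1-\varepsilon)d}\ \text{ on }|z|=K.$$
This is possible because $Q(0)\ne0$ and $(1-\varepsilon)d<d-1$. The three regions
$$|z|<1/K,\qquad1<|z|<r^2,\qquad|z|>K$$
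contain no root of $Q$. For large $J$, they contain every root of $\tilde Q$ except $\tilde\theta$. Indeed, the other root of $\tilde Q$ in the unit disc tends to $0$, and (8) excludes roots in $r^2\le|z|\le K$. Moreover $\Phi$ is regular at $0$, since $j\ge1$, and (12) shows that $\Phi(z)=O(|z|^{-2})$ at infinity. Consequently $\Sigma-\operatorname{Res}_{\tilde\theta}\Phi$ is a signed sum of the integrals $\frac1{2\pi i}\int\Phi\,dz$ over the circles of radii $1/K$, $1$, $r^2$ and $K$.

On the first three circles, (8), (11) and (12) give
$$|P|\le(\ell+1)\lambda^{(1+\varepsilon)\ell},\qquad|\tilde Q|\gg\lambda^J,\qquad|z/Q|^j\le\lambda^{J-(1+2\varepsilon)\ell}.$$
On the last circle, they give
$$|P|\le(\ell+1)(\lambda K)^\ell,\qquad|\tilde Q|\gg(\lambda K/r)^J\ge(\lambda K)^J\lambda^{-\varepsilon\ell},\qquad|z/Q|^j\le(\lambda K)^{J-(1+2\varepsilon)\ell}.$$
In all four cases $|z\Phi(z)|\ll\ell\lambda^{-\varepsilon\ell}$, with a constant independent of $J$, $\ell$ and $P$. This bound tends to $0$ as $J\to\infty$, uniformly for $\ell\ge J$. By (13), we conclude that for large $J$
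$$\frac14\le|\operatorname{Res}_{\tilde\theta}\Phi|=\frac{|P(\tilde\theta)|\,\tilde\theta^{\,j-1}}{|\tilde Q'(\tilde\theta)|\,|Q(\tilde\theta)|^j}.$$
The lemma follows, since $\tilde\theta<1$ and $|\tilde Q'(\tilde\theta)|\ge4$ for large $J$. ∎

## 6. The basic construction.

Put $\lambda=e^\kappa$ and $\varepsilon_k=1/(k+1)$. We construct admissible polynomials $Q_k$, with degrees $d_k$ and principal roots $\theta_k$. Start with $Q_0=X^3+200X^2-100X+2$ and any $r_0$ with $1<r_0<\min(2,\lambda)$.

Given $Q_k$ and $r_k$, let $Q_{k+1}$ be a polynomial $\tilde Q$ supplied by Lemma 4, so that $d_{k+1}=J+2$. We take $J$ large enough for the following conditions to hold:

- the conclusion of Lemma 5 is valid with $\varepsilon=\varepsilon_k$, if $k\ge1$;
- $d_{k+1}>(k+2)d_k$ and $\frac12\lambda^J>\lambda^{(1-\varepsilon_{k+1})d_{k+1}}$;
- the implied constants in (10) lie between $1/J$ and $J$;
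- $|\theta_{k+1}-\theta_k|\le\frac12|\theta_k-\theta_{k-1}|$, if $k\ge1$.

By (9), the second condition and continuity, we can then choose $r_{k+1}>1$ so that $Q_{k+1}$, $r_{k+1}$ and $\varepsilon_{k+1}$ satisfy (11). These inequalities imply the hypotheses of Lemma 4, so the construction continues.

From now on, $o(1)$ refers to $k\to\infty$. We have $r_k\to1$, and (9) gives $m(Q_k)=\kappa d_k+O(1)$. By (10), both $|\theta_{k+1}-\theta_k|$ and $|Q_k(\theta_{k+1})|$ are therefore of the form
$$\exp\big(-(2+o(1))\kappa d_kd_{k+1}\big). \tag{14}$$
The sequence $(\theta_k)$ converges to some $\zeta\in[2/5,3/5]$, and $|\zeta-\theta_k|\le2|\theta_{k+1}-\theta_k|$. Since $|Q_k'|\le e^{O(d_k)}$ on $[0,1]$, we get
$$\max\{|\zeta-\theta_k|,\ |Q_k(\zeta)|\}\le\exp\big(-(2-o(1))\kappa d_kd_{k+1}\big). \tag{15}$$
If $\zeta$ were algebraic, then $Q_k(\zeta)$ would be non-zero for large $k$, because $Q_k$ is irreducible of large degree. Liouville's inequality would give $|Q_k(\zeta)|\ge e^{-O(d_k)}$, contrary to (15). So $\zeta$ is transcendental.

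Let us prove part (i) of the proposition. We use the inequality
$$\lfloor x\rfloor\,T\ge(1-T^{-1/2})\,x^2\qquad(1\le x\le T), \tag{16}$$
which is seen by treating separately the cases $x\le\sqrt T$ and $x>\sqrt T$. Put $N_k=d_k+2/\kappa$. By (9), we have $|Q_k|\le e^{\kappa N_k}$ on the unit circle, so $t(Q_k^j)\le jN_k$ for every $j\ge1$. For $N_k\le N<N_{k+1}$, take $P=Q_k^j$ with $j=\lfloor N/N_k\rfloor$. Then $P\in\mathcal P_N$. Apply (15), and then (16) with $x=N/N_k$ and $T=N_{k+1}/N_k\to\infty$. This gives
$$-\log|P(\zeta)|\ge(2-o(1))\,\kappa jN_kN_{k+1}\ge(2-o(1))\,\kappa N^2.$$

We turn to part (ii). Let $P\in\mathcal P_N$ have an odd constant term. Define $k$ and $\ell$ by
$$\tfrac12d_{k+1}\le N<\tfrac12d_{k+2},\qquad\ell=\max(N,d_{k+1}).$$
Then $\ell\le2N$ and $\ell\le\frac12d_{k+2}$. Apply Lemma 5 to the pair $Q_k$, $Q_{k+1}$. The integer $j$ in (12) satisfies $jd_k\le\ell-d_{k+1}+o(\ell)$. By (14),
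$$-\log|P(\theta_{k+1})|\le2\kappa\,d_{k+1}(\ell-d_{k+1})+o(d_{k+1}\ell). \tag{17}$$
The right-hand side is at most $(1+o(1))\kappa d_{k+1}d_{k+2}$. On the other hand, (15) gives
$$|P(\zeta)-P(\theta_{k+1})|\le\ell^2\lambda^\ell\,|\zeta-\theta_{k+1}|\le\exp\big(-(2-o(1))\kappa d_{k+1}d_{k+2}\big).$$
Hence $|P(\zeta)|\ge\frac12|P(\theta_{k+1})|$ for large $N$.

Finally, the product $d_{k+1}(\ell-d_{k+1})$ vanishes if $\ell>N$, and it is at most $N^2/4$ if $\ell=N$. Thus (17) yields
$$-\log|P(\zeta)|\le\big(\tfrac12+o(1)\big)\kappa N^2.$$
This proves the proposition, and with it Theorem 1.

## 7. Arbitrary growth ratios.

It remains to prove the converse half of Theorem 2. Lemma 4 allows a new value of $\lambda$ at each step, and Lemma 5 is not needed here.

Put $\kappa_k=(b/a)^k$. Start from the same $Q_0$. To pass from $Q_k$ to $Q_{k+1}$, apply Lemma 4 with $\lambda=e^{\kappa_{k+1}}$, and with $r>1$ so close to $1$ that the hypotheses hold and $\log r\le\kappa_{k+1}/(k+2)$. Put $s_k=\kappa_kd_k+2$. By (9), for $k\ge1$ and $j\ge1$ we have
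$$m(Q_k)=\kappa_k(d_k-2)+O(1),\qquad\log H(Q_k^j)\le js_k.$$

We choose each $d_{k+1}$ very large in terms of the preceding data. In this way we ensure that
$$\frac{d_{k+1}}{d_k}\to\infty,\qquad\frac{\kappa_kd_k}{\log d_k}\to\infty,$$
and that the distances $|\theta_{k+1}-\theta_k|$ are at least halved at each step. We also ensure that the constants in (10), and the maximum of $|Q_k'|$ on $[0,1]$, are absorbed by the error term below. By (10), the limit $\xi$ of the principal roots then satisfies
$$-\log|Q_k(\xi)|\ge(1-o(1))(\kappa_k+\kappa_{k+1})\,d_kd_{k+1}. \tag{18}$$
The right-hand side divided by $d_k+s_k$ tends to infinity. As in Section 6, Liouville's inequality shows that $\xi$ is transcendental.

Put
$$T_k=\min\Big\{\frac{d_{k+1}}{a\,d_k},\ \frac{s_{k+1}}{b\,s_k}\Big\}.$$
By the choice of $\kappa_k$, the ratio of the two terms tends to $1$. Thus $T_k\to\infty$, and (18) becomes
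$$-\log|Q_k(\xi)|\ge(a+b-o(1))\,T_kd_ks_k. \tag{19}$$
For each large $k$, list in increasing order the pairs
$$(\delta,\sigma)=(xd_k,\ xs_k),\qquad1\le x\le T_k,\quad xd_k\in\mathbf Z.$$
Let $(\delta_n,\sigma_n)$ be the sequence obtained by writing these lists one after another. Within a list, the ratios of consecutive terms tend to $1$. From the end of one list to the start of the next, the two ratios are at least $a$ and $b$, and they tend to $a$ and $b$. Moreover $\sigma\ge\kappa_k\delta$ and $\delta\ge d_k$ in the $k$-th list. So both sequences are non-decreasing and satisfy (1).

To the pair $(xd_k,xs_k)$ we attach $P=Q_k^{\lfloor x\rfloor}$. It has degree at most $\delta$ and logarithmic height at most $\sigma$. By (19) and (16),
$$-\log|P(\xi)|\ge(a+b-o(1))\,\lfloor x\rfloor T_k\,d_ks_k\ge(a+b-o(1))\,\delta\sigma.$$
This completes the proof of Theorem 2.
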